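\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\newtheorem{deff}{Definition}
\newtheorem{propos}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{cor}{Corollary}
\newcommand{\proof}{\noindent{\bf Proof.}~}
\newcommand{\heading}[1]{\vskip 4mm\begin{center}\large\bf #1\end{center}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\M}{{\cal M}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\dv}{{\rm div}\,}
\newcommand{\so}{{\mathfrak{so}}}

\begin{document}

\begin{center}
{\bf\large Families of Hyperk\"ahler Metrics and\\ the Existence of MBM Classes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\vskip 8mm

The K\"ahler cone of a K3 surface is cut out of the positive cone by the $(-2)$-curves. On a compact irreducible hyperk\"ahler manifold of any dimension this role is played by the MBM classes of Amerik and Verbitsky \cite{AV1}. Up to a factor, these are the classes of rational curves of negative square which persist as long as the class remains of type $(1,1)$. They give the walls of the K\"ahler chambers and the non-separated points of the moduli space. They also determine which periods are missed by Ricci-flat metrics \cite{AV2}.

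The general theory describes these classes without producing any. For the known deformation types they are read off from explicit models (see the survey \cite{AV4}). For $b_2\geq5$ the primitive ones form finitely many monodromy orbits \cite{AV3}, but that theorem allows the set to be empty. Their relation to Riemann--Roch polynomials is studied in \cite{Vi}. The recent proofs of the hyperk\"ahler SYZ conjecture \cite{EM,OA} provide Lagrangian fibrations, which do not by themselves give a curve of negative square. We know of no existence theorem covering all deformation types.

In this paper we prove that {\it every compact irreducible hyperk\"ahler manifold with $b_2\geq4$ has MBM classes}. For $b_2=3$ there are no negative classes, so this is the complete answer. More precisely, every subspace of $H^2(M,\R)$ of signature $(3,1)$ contains a positive three-plane orthogonal to an MBM class. It follows that for $b_2\geq 4$ every hyperk\"ahler metric has a rational curve in one of its complex structures, and that every deformation class contains a crepant resolution of a singular projective variety.

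The method is related to the work of Gerasimov and Kotov \cite{GK}. They observed that an exact $Sp(1)$-invariant form is $dd_Id_Jd_K$-exact, so that one potential serves all the complex structures, and they applied this to the index forms of families of hyperholomorphic bundles. We let the metric vary instead of the bundle. Over a hyperbolic three-space of metrics, the fibre integral of the $(2n+1)$-st power of a two-form is then expressed through the potential of $\alpha\wedge\alpha$, where $\alpha$ is an invariant harmonic form. The closedness of this fibre integral turns into a triangular system of Laplace equations with positive eigenvalues. If there were no walls, the system would have a non-negative solution on an arithmetic quotient, and we show that it has none.

Several ingredients have precedents. Our extension of two-forms to the total space is the coupling form construction \cite{GLS}, and for K3 surfaces the connection we use appears in \cite{Do}. Green's function pairings of harmonic forms on K3 surfaces occur as string couplings, for which supersymmetry and duality predict differential equations on the moduli space \cite{LSWY}. In genus two the Kawazumi--Zhang invariant satisfies an equation of this kind \cite{DGPR}. Automorphic forms were used to force degenerations of K3 surfaces in \cite{BKPS}.

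The first part of the paper is local on the moduli space and derives the Laplace equations. The second part applies them to the period domain. Two auxiliary arguments are placed in the appendices. The SYZ theorem is used only at the cusps, in Appendix B, and the existence of MBM classes for $b_2\geq5$ is also proved there without it.

\heading{Transgression of harmonic two-forms in families}

We first consider one metric, then an arbitrary family, and then families parameterized by hyperbolic space.

Let $M$ be a compact manifold of real dimension $4n$ with holonomy $Sp(n)$. Write $I_1,I_2,I_3$ for $I,J,K$, and put $\omega_a=g(I_a\cdot,\cdot)$. For an induced complex structure $C$ let $d_C$ be the differential of \cite{GK}, and put $d_a=d_{I_a}$. With $\Delta=dd^*+d^*d$, we have on functions
\[
d_Cf=g(C\nabla f,\cdot),\qquad \Lambda_Cdd_Cf=-\Delta f .
\]
The space $H=H^2(M,\R)$ carries the Beauville--Bogomolov--Fujiki form $q$ of signature $(3,b_2-3)$, and $\int_Mx^{2n}=c\,q(x)^n$. We normalize metrics by $q([\omega_a])=1$. The {\it period} of the metric is the positive three-plane $P$ spanned by the $[\omega_a]$.

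A class $\alpha\in P^\perp$ and its harmonic representative are denoted by the same letter. This form is primitive and of type $(1,1)$ for every $C$, hence $Sp(1)$-invariant. Each tangent space therefore splits orthogonally into quaternionic lines $\HH_1,\dots,\HH_n$ so that
\[
\alpha=\sum_i\lambda_i\alpha_i,\qquad |\alpha|^2=2\sum_i\lambda_i^2,
\]
where $\alpha_i$ is anti-self-dual on $\HH_i$ and $\alpha_i^2=-2\vol_i$. Put
\[
v=y_1\omega_1+y_2\omega_2+y_3\omega_3+y_0\alpha,\qquad u=y_1^2+y_2^2+y_3^2,\qquad w=y_0^2 .
\]
The component $v_i$ of $v$ on $\HH_i$ satisfies $v_i^2=2(u-w\lambda_i^2)\vol_i$. Hence
\begin{align}
v^{2n}&=(2n)!\prod_i(u-w\lambda_i^2)\,\vol, \label{top}\\
v^{2n-1}&=(2n-1)!\sum_iv_i\wedge\prod_{l\neq i}(u-w\lambda_l^2)\vol_l . \label{subtop}
\end{align}
From now on $q(\alpha)=-1$. Comparing (\ref{top}) with the Fujiki relation, we see that the mean value of $|\alpha|^2$ is $2n$.

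\begin{propos}\label{pot}
There is a function $f$ of mean zero with $\Delta f=2n-|\alpha|^2$, and it has the following property for every induced complex structure $C$. Suppose that the metric and the class $\alpha\in P^\perp$ vary so that, to first order, $C$ is fixed, $\dot\omega_C=\alpha$ and $[\dot\alpha]=[\omega_C]$. Then
\[
\dot\alpha=\omega_C+dd_Cf .
\]
\end{propos}
\proof The form $\alpha\wedge\alpha$ is closed and $Sp(1)$-invariant. By \cite[Proposition 2]{GK} it differs from its harmonic part by $dd_Id_Jd_K\tau$ for a function $\tau$. Apply $\Lambda_I^2$, using $\Lambda_I^2(\alpha\wedge\alpha)=-2|\alpha|^2$ and the identity $\Lambda_I^2dd_Id_Jd_K\tau=2\Delta^2\tau$ of \cite{GK}. This gives $\Delta^2\tau=2n-|\alpha|^2$, and we put $f=\Delta\tau$.

For the given variation, $\dot\alpha-\omega_C$ is exact and of type $(1,1)$, so it equals $dd_Cf'$ for some function $f'$. Differentiating $\alpha\wedge\omega_C^{2n-1}=0$ gives
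\[
(\omega_C+dd_Cf')\wedge\omega_C^{2n-1}+(2n-1)\,\alpha^2\wedge\omega_C^{2n-2}=0 .
\]
This says that $\Lambda_Cdd_Cf'=|\alpha|^2-2n$. Hence $f'-f$ is constant. $\blacksquare$

\begin{deff}
A hyperk\"ahler family is a smooth fibre bundle $\pi:\M\to B$ with fibre $M$, together with smoothly varying normalized hyperk\"ahler structures on the fibres and a flat identification of their second cohomology with $H$.
\end{deff}

Such a family has a unique connection for which the horizontal derivatives of the $\omega_a$ are harmonic on the fibres (Appendix A). It does not change if the triple $\omega_a$ is rotated by a function $B\to SO(3)$. We say that a form on $\M$ has bidegree $(p,r)$ if it has $p$ horizontal and $r$ vertical arguments. Then $d=d_v+d_h+\iota$, where the terms have bidegrees $(0,1)$, $(1,0)$, $(2,-1)$, and $\iota$ is contraction with the curvature.

\begin{propos}\label{lift}
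For $x\in H$ there is a unique two-form $\tilde x=x^{(0)}+x^{(1)}+x^{(2)}$ on $\M$, with $x^{(p)}$ of bidegree $(p,2-p)$, such that

(i) along the fibres $x^{(0)}$ is the harmonic representative of $x$, the form $x^{(1)}$ is coclosed, and $x^{(2)}$ has mean zero;

(ii) $d\tilde x=\pi^*o(x)$ for a three-form $o(x)$ on $B$.

\noindent The forms $\tilde x$ and $o(x)$ are linear in $x$. The two-form $\eta(x)=\pi_*(\tilde x^{\,2n+1})$ satisfies
\begin{equation}\label{closed}
d\eta(x)=(2n+1)\,c\,q(x)^n\,o(x).
\end{equation}
\end{propos}
\proof The class $x$ is constant, so $d_hx^{(0)}$ is exact along the fibres. As $b_1(M)=0$, the equation $d_vx^{(1)}=-d_hx^{(0)}$ has a unique coclosed solution. The closed form $d(x^{(0)}+x^{(1)})$ has horizontal degree at least two. Its $(2,1)$-part is therefore $d_v$-closed, and it equals $-d_vx^{(2)}$ for a unique $x^{(2)}$ of mean zero. Now $d\tilde x$ is closed and of bidegree $(3,0)$, so it comes from $B$. Formula (\ref{closed}) follows from the Fujiki relation. $\blacksquare$

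\medskip
Thus $\eta$ is a closed two-form with values in the polynomials of degree $2n+1$ on $H$, taken modulo $q^nH^*$. Up to a constant it is the term of highest degree in $x$ in the two-form component of the index density $\pi_*(e^{\tilde x}\widehat A)$.

Now let $W\subset H$ have signature $(3,1)$, and let $B_W$ be one sheet of the hyperboloid $\{\alpha\in W: q(\alpha)=-1\}$. This is the hyperbolic three-space. Its tangent space at $\alpha$ is the positive three-plane $\alpha^\perp\cap W$.

\begin{deff}
A hyperbolic family is a hyperk\"ahler family over an open subset of $B_W$ whose period at each point $\alpha$ is $\alpha^\perp\cap W$.
\end{deff}

Each fibre of such a family comes with a form $\alpha$, and so with a function $f$. Let $|df|_i$ be the length of the component of $df$ along $\HH_i$. Define numbers $h_1,\dots,h_n$ by
\begin{equation}\label{hdef}
\begin{split}
h(u,w)&=\int_M\Big(f\prod_i(u-w\lambda_i^2)+w\sum_i|df|_i^2\prod_{l\neq i}(u-w\lambda_l^2)\Big)\vol\\
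&=\sum_{j=1}^nh_j\,w^j(u-w)^{n-j}.
\end{split}
\end{equation}
There is no term with $j=0$ because $f$ has mean zero. The $h_j$ depend only on the metric and on $\alpha$, and they do so smoothly. Since $\sum\lambda_i^2=n-\frac12\Delta f$, the first of them is
\begin{equation}\label{h1}
h_1=\int_M\Big(\tfrac12f\Delta f+|df|^2\Big)\vol=\tfrac32\int_M|df|^2\,\vol\ \geq0 .
\end{equation}

At a point $\alpha\in B_W$, write a fixed $x\in W$ as $x=y+y_0\alpha$ with $y$ tangent to $B_W$. Then $u=|y|^2$, $w=y_0^2$ and $q(x)=u-w$. We write $\nabla^2={\rm div\,grad}$ for the Laplacian of $B_W$.

\begin{propos}\label{system}
For a hyperbolic family and $x\in W$ one has $\eta(x)=-(2n+1)!\;\iota_Z\vol_{B_W}$, where
\begin{equation}\label{Z}
Z\equiv\sum_{j=1}^nq^{\,n-j}y_0^{2j}\Big(h_j\,y+\frac{y_0}{2j+1}\nabla h_j\Big)\pmod{q^nW^*}.
\end{equation}
Moreover, with $h_{n+1}=0$,
\begin{equation}\label{PDE}
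\nabla^2h_j=(2j+1)(2j+3)\,h_j+(2j+1)(2j+2)\,h_{j+1},\qquad j=1,\dots,n .
\end{equation}
\end{propos}
\proof The classes $x_a=[\omega_a]$ form an orthonormal frame on $B_W$. Let $e^a$ be the dual coframe and $\theta_{ab}$ the Levi-Civita connection forms. Then $dx_a=\sum_b\theta_{ab}x_b+e^a\alpha$ and $d\alpha=\sum_ae^ax_a$. By Proposition \ref{lift}, modulo forms pulled back from the base,
\begin{equation}\label{str}
d\tilde x_a=\sum_b\theta_{ab}\wedge\tilde x_b+e^a\wedge\tilde\alpha,\qquad
d\tilde\alpha=\sum_ae^a\wedge\tilde x_a .
\end{equation}
We may assume that $\theta$ vanishes at the point under consideration.

Consider the $(1,2)$-components of (\ref{str}). The choice of the connection gives $x_a^{(1)}=0$. In the direction $x_b$ we have $\dot\omega_b=\alpha$, while the other two K\"ahler forms are stationary, and hence so is $I_b$. Proposition \ref{pot} gives $d_h\alpha=\sum_be^b\wedge(\omega_b+dd_bf)$. The forms $d_bf$ are coclosed, so
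\[
\alpha^{(1)}=\sum_be^b\wedge d_bf .
\]

Next take the coefficient of $e^1\wedge e^2$ in the $(2,1)$-component of the first equation in (\ref{str}). It reads
\[
\iota_U\omega_a+d\zeta_a=\delta_{a1}\,d_2f-\delta_{a2}\,d_1f,\qquad a=1,2,3 .
\]
Here $U$ is a vertical vector field coming from the curvature, and $\zeta_a$ is the corresponding coefficient of $x_a^{(2)}$. One solution is $U=-K\nabla f$, $\zeta_1=\zeta_2=0$, $\zeta_3=-f$. It is the only one with $\zeta_a$ of mean zero, because $M$ has no Killing fields. By cyclic symmetry $x_a^{(2)}=-f*e^a$.

Write $\alpha^{(2)}=\sum_ag_a*e^a$; the functions $g_a$ will not be needed explicitly. Then
\[
\tilde x=v+y_0\sum_be^b\wedge d_bf+\sum_a(y_0g_a-y_af)*e^a .
\]
Put $\beta_1=d_2f\wedge d_3f$, and define $\beta_2,\beta_3$ cyclically. The square of the middle term is $-2w\sum_a*e^a\wedge\beta_a$. Hence
\[
\eta(x)=(2n+1)\sum_a*e^a\int_M\Big((y_0g_a-y_af)\,v^{2n}-2n\,w\,\beta_a\wedge v^{2n-1}\Big).
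\]
On the line $\HH_i$ we have $\beta_a\wedge\omega_b=\delta_{ab}|df|_i^2\vol_i$. So there $\beta_a\wedge v_i=(y_a|df|_i^2+y_0\kappa_{ai})\vol_i$, with $\kappa_{ai}$ independent of $x$. Formulas (\ref{top}) and (\ref{subtop}) now give $\eta(x)=-(2n+1)!\,\iota_Z\vol_{B_W}$ with
\[
Z=h\,y+y_0k,\qquad k=\sum_{j=0}^nk_j\,w^jq^{\,n-j}.
\]
Here $h$ is the polynomial (\ref{hdef}), and the $k_j$ are vector fields on the base.

It remains to use (\ref{closed}), which says that $\dv Z\in q^nW^*$. Since $x$ is constant, $\nabla y=-y_0\,{\rm Id}$ and $\nabla y_0=-y$, and so $\nabla w=-2y_0y$. Let $D$ denote $\partial/\partial w$ at fixed $q$. Then
\[
\dv Z=\big\langle y,\ \nabla h-(1+2wD)k\big\rangle+y_0\big(\dv k-(3+2(q+w)D)h\big),
\]
where on the right $\nabla$ and div act only on the coefficients $h_j$ and $k_j$. The coefficients of $w^jq^{\,n-j}$ with $j\geq1$ must vanish:
\[
\nabla h_j=(2j+1)k_j,\qquad \dv k_j=(2j+3)h_j+(2j+2)h_{j+1}.
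\]
These equations give (\ref{Z}) and (\ref{PDE}). $\blacksquare$

\begin{propos}\label{nonzero}
The function $h_1$ of a hyperbolic family does not vanish identically.
\end{propos}
\proof Otherwise $f=0$ on every fibre, by (\ref{h1}). Trivialize the family horizontally along a short geodesic, and take a parallel frame with $x_1$ tangent to the geodesic. Then $\dot\omega_1=\alpha$, $\dot\alpha=\omega_1$ and $\dot\omega_2=0$. Thus $\omega_1(t)=\omega_1\cosh t+\alpha\sinh t$, while $\omega_1(t)^{2n}=\omega_2^{2n}$ is constant. By (\ref{top}),
\[
\prod_i\big(1+(1-\lambda_i^2)\sinh^2t\big)=1
\]
for all small $t$. Hence $\lambda_i^2=1$ everywhere, and $(g,\alpha)$ is an almost K\"ahler structure. By Sekigawa's theorem \cite{Se}, a compact almost K\"ahler Einstein manifold of non-negative scalar curvature is K\"ahler. So $\alpha$ is parallel. But the only parallel two-forms for holonomy $Sp(n)$ are the combinations of the $\omega_a$. $\blacksquare$

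\heading{Walls in the period domain}

We identify $H_2(M,\Q)$ with $H^2(M,\Q)$ by means of $q$, and we fix a connected component of the moduli space of marked deformations of $M$. This choice orients the positive three-planes in $H$.

\begin{deff}{\rm\cite{AV1}}
A class $\delta\in H^2(M,\Z)$ with $q(\delta)<0$ is MBM if a non-zero multiple of $\delta$ is represented by a curve on a deformation of $M$ whose Picard group is spanned over $\Q$ by $\delta$.
\end{deff}

We use the following known facts.

(a) The hyperplanes orthogonal to the MBM classes of type $(1,1)$ divide the positive cone into chambers. These chambers are the K\"ahler cones of the marked manifolds with the given period \cite{AV1,Mar}. A class in the positive cone is K\"ahler if and only if it is positive on all rational curves \cite{Bo,Hu2}.

(b) Let $F$ be the set of oriented $q$-orthonormal triples $(x_1,x_2,x_3)$ in $H$ whose span is orthogonal to no MBM class. The set $F$ is open. Each of its points is the triple of K\"ahler classes of a marked hyperk\"ahler manifold in our component, which is unique up to marked isomorphism \cite{Ve,Mar,AV2}. Locally on $F$ these manifolds form hyperk\"ahler families, obtained from the Kuranishi family and Yau's theorem. Two such families are locally isomorphic, since the Kuranishi family is universal.

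(c) The monodromy group has finite index in $O(H^2(M,\Z))$ \cite{Ve}. Let $\Gamma$ be its intersection with $G=SO_0(H)$. The group $\Gamma$ preserves the set of MBM classes, and it acts on the manifolds in (b) by changing the marking.

It follows that the $h_j$ are smooth $\Gamma$-invariant functions of the pair $(P,\alpha)$, where $P$ is orthogonal to no MBM class. Likewise $\eta$ is a well defined $\Gamma$-equivariant form on $F$.

\begin{theorem}\label{main}
Let $M$ be a compact irreducible hyperk\"ahler manifold. Every subspace $W\subset H^2(M,\R)$ of signature $(3,1)$ contains a positive three-plane orthogonal to an MBM class. In particular, $M$ has an MBM class if and only if $b_2(M)\geq4$.
\end{theorem}

Call $W$ {\it free} if it violates the theorem. Then all of $B_W$ is covered by hyperbolic families, and (\ref{PDE}) holds everywhere on it.

The mechanism is easiest to see when $W$ is rational and contains no rational isotropic vector. Then $\Gamma$ contains a cocompact lattice of $SO_0(W)$. Integrate (\ref{PDE}) over the compact quotient of $B_W$, for $j=n,n-1,\dots,1$ in turn. All the $h_j$ have integral zero. Since $h_1\geq0$, this contradicts Proposition \ref{nonzero}. For $b_2\geq7$ such a $W$ always exists: by the Hasse--Minkowski theorem the form $\langle1,1,1,-7\rangle$ embeds in $H^2(M,\Q)$. The general case requires a treatment of cusps and of irrational subspaces.

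\vspace{5mm}\centerline{\bf Proof of the theorem.}\vspace{5mm}

Let $W$ be rational and free. The elements of $\Gamma$ acting trivially on $W^\perp$ form an arithmetic lattice in $SO_0(W)$. Choose a torsion-free subgroup $\Gamma_W$ of finite index in it whose cusp stabilizers are unipotent.

A cusp of $\Gamma_W\backslash B_W$ corresponds to an integral isotropic vector $\ell\in W$. We choose its sign so that $q(\ell,\alpha)<0$, and we define the height $t$ by $q(\ell,\alpha)=-e^{-t}$. Then
\[
\ell=e^{-t}(x_1+\alpha),
\]
where $x_1=\nabla t$ is the unit vector pointing to the cusp. Complete $x_1$ to a frame invariant under the unipotent group fixing $\ell$. The level sets of $t$ are tori $T_t$ of area proportional to $e^{-2t}$. Let $\bar h_j(t)$ be the mean of $h_j$ over $T_t$.

\begin{lemma}\label{cusp}
The functions $\bar h_j$ and $\bar h_j'$ are bounded as $t\to\infty$.
\end{lemma}
\proof Let $\Box$ be the Laplace operator of the form $q$ on $W$. For a polynomial $p$ of degree $2n+1$ on $W$ and $1\leq j\leq n$ put
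\[
\Phi_j(p)=(\Box^{\,n-j}p)(\ell).
\]
This functional is invariant under the stabilizer of $\ell$. If $r$ is homogeneous of degree $s$, then
\[
\Box(q^mr)=4m(m+s+1)\,q^{m-1}r+q^m\Box r .
\]
Let $s=2i+1$. Since $q(\ell)=0$, we find that $\Phi_j(q^{n-i}r)=0$ for $i<j$, and that $\Phi_j(q^{n-j}r)$ is a fixed positive multiple of $r(\ell)$. In particular $\Phi_j$ vanishes on $q^nW^*$.

So $\Phi_j(\eta)$ is a closed scalar two-form on the cusp. We prove in Appendix B that
\begin{equation}\label{flux}
\int_{T_t}\Phi_j(\eta)=0,\qquad j=1,\dots,n .
\end{equation}
In the moving frame $\ell$ has coordinates $y_1=y_0=e^{-t}$ and $y_2=y_3=0$. Substitute (\ref{Z}) in (\ref{flux}) and cancel the common power of $e^t$. We obtain
\[
\bar h_j+\frac{1}{2j+1}\,\bar h_j'=\sum_{i>j}\big(c_{ij}\bar h_i+c'_{ij}\bar h_i'\big)
\]
with constant coefficients. When the right side is bounded, so are $\bar h_j$ and $\bar h'_j$. The lemma follows by descending induction on $j$. $\blacksquare$

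\begin{lemma}\label{rat}
No rational subspace $W$ is free.
\end{lemma}
\proof Suppose that $W$ is free, and let $Y_t$ be the compact manifold obtained from $\Gamma_W\backslash B_W$ by cutting off all cusps at height $t$. The integral of $\nabla^2h_j$ over $Y_t$ is a sum, over the cusps, of constant multiples of $e^{-2t}\bar h_j'(t)$. By Lemma \ref{cusp} it tends to zero. Equation (\ref{PDE}) and descending induction give $\int_{Y_t}h_j\to0$ for every $j$. Since $h_1\geq0$, it vanishes identically, against Proposition \ref{nonzero}. $\blacksquare$

\medskip
Now let $W$ be an arbitrary free subspace, and put $S=SO_0(W)$. This group is generated by unipotent elements. By Ratner's theorem \cite{Ra}, the closure of $\Gamma S$ in $G$ is $\Gamma L$, where $L\supset S$ is a closed connected subgroup and $\Gamma\cap L$ is a lattice in $L$. The isotypic decomposition of $\so(H)$ under $S$ is
\[
\so(H)=\so(W)\oplus(W\otimes W^\perp)\oplus\so(W^\perp).
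\]
The Lie algebra of $L$ meets the middle summand in $W\otimes W_1$ for some $W_1\subset W^\perp$. Taking brackets, we see that
\[
L=SO_0(V)\times L_0,\qquad V=W\oplus W_1,
\]
where $L_0$ is a compact group acting on the negative definite space $V^\perp$.

\begin{lemma}\label{allfree}
Every subspace $W'\subset V$ of signature $(3,1)$ is free.
\end{lemma}
\proof These subspaces are the $gW$ with $g\in L$. Fix an MBM class $\delta$. A positive three-plane in $W'$ is orthogonal to $\delta$ exactly when the projection $\delta_{W'}$ is zero or has negative square.

The inequality $q(\delta_{gW})<0$ is an open condition on $g$. It fails on $\Gamma S$, hence also on $L$. Suppose next that $\delta_{W'}=0$. Then $\delta_V$ is zero or has negative square. The first case is excluded because $W$ is free. In the second case $\delta_V$ lies in some $gW$, and this has just been excluded. $\blacksquare$

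\medskip
Fix $\alpha\in B_W$ with period $P$. By Lemma \ref{allfree}, the functions $g\mapsto h_j(gP,g\alpha)$ are defined and smooth on $(\Gamma\cap L)\backslash L$. The Casimir operator of $S$, suitably normalized, acts on them as $\nabla^2$. If this quotient is compact, we integrate (\ref{PDE}) against its invariant measure. As before we get $h_1=0$, which contradicts Proposition \ref{nonzero}.

Suppose that the quotient is not compact. The projection of $\Gamma\cap L$ to $SO_0(V)$ is then a non-uniform lattice. It contains a non-trivial unipotent element by the Kazhdan--Margulis theorem, and it is Zariski dense by Borel's theorem (see \cite{Rag} for both). A preimage of this element in $\Gamma\cap L$ is an integral matrix with all eigenvalues of modulus one, so one of its powers is unipotent and non-trivial.

Consider the span of the images of $\gamma-1$ over all unipotent $\gamma\in\Gamma\cap L$. It is a non-zero rational subspace of $V$ invariant under $\Gamma\cap L$, so it equals $V$. Thus $V$ is rational and contains a rational subspace of signature $(3,1)$. Lemmas \ref{rat} and \ref{allfree} now contradict each other. Hence no subspace is free.

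Finally, subspaces of signature $(3,1)$ exist exactly when $b_2\geq4$, and for $b_2=3$ the form $q$ is positive definite. $\blacksquare$

\begin{cor}
Let $M$ be a compact irreducible hyperk\"ahler manifold with $b_2\geq4$.

(i) Take any hyperk\"ahler metric on $M$, and any harmonic two-form $\alpha$ which is $L^2$-orthogonal to the $\omega_a$ and has the same $L^2$-norm as they do. Then in some induced complex structure there is a rational curve $R$ with
\[
\Big|\int_R\alpha\Big|>{\rm Area}(R).
\]

(ii) $M$ is deformation equivalent to a crepant resolution of a singular projective variety.

(iii) The period map is not injective on any connected component of the marked moduli space, and some positive three-planes are not periods of hyperk\"ahler metrics.
\end{cor}
\proof (i) With our normalization $q(\alpha)=-1$. Apply the theorem to $W=P\oplus\R\alpha$. The resulting MBM class $\delta$ has $\delta_P\neq0$, since $P$ is a period. So $\delta_W$ has negative square, that is, $|q(\delta,\alpha)|>|\delta_P|$. Choose $C$ with $[\omega_C]=\delta_P/|\delta_P|$. Then $\delta$ is of type $(1,1)$ for $C$, and it is orthogonal to $[\omega_C]+s\alpha$ for some $|s|<1$. This class lies in the positive cone and is not K\"ahler. By (a) it is non-positive on some rational curve $R$, which gives the inequality.

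(ii) Take an MBM class $\delta$ and an integral class $l\perp\delta$ with $q(l)>0$. Choose a period orthogonal to both, with $l$ in the positive cone, and a chamber whose closure contains $l$. The corresponding manifold is projective \cite{Hu1}, and $l$ is nef and big on it but not ample. The base point free theorem gives a birational contraction which is not an isomorphism. Its image is singular because the canonical bundle is trivial.

(iii) For the period chosen in (ii) there are at least two chambers, and hence two marked manifolds. A three-plane orthogonal to $\delta$ is not a period, by (a). $\blacksquare$

\medskip
The case $n=1$ shows the structure in its simplest form. There the system (\ref{PDE}) is the single equation
\[
\nabla^2h_1=15\,h_1,\qquad h_1=\tfrac32\int_M(|\alpha|^2-2)\,\Delta^{-1}(|\alpha|^2-2)\,\vol .
\]
The MBM classes of a K3 surface are the multiples of the roots. The theorem then says that for every negative definite $18$-dimensional subspace $N\subset H$, some root either lies in $N$ or projects to a vector of $N$ of square greater than $-2$. On a flat four-torus, by contrast, $f=0$ and there are no walls. This is the possibility which Proposition \ref{nonzero} excludes for holonomy $Sp(n)$.

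\heading{Appendix A: The connection of a hyperk\"ahler family}

We show that a hyperk\"ahler family has a unique connection for which the horizontal derivatives of the $\omega_a$ are harmonic.

Fix a tangent vector to the base and differentiate along it in any local trivialization. Write
\[
[\dot\omega_a]=\sum_b\theta_{ab}[\omega_b]+\xi_a,
\]
with $\theta$ skew and $\xi_a\in P^\perp$. Let $\chi_a$ be the harmonic form in the class $[\dot\omega_a]$.

The triple $(\chi_a)$ is the sum of the first variations of four families of hyperk\"ahler structures. One of them rotates the $\omega_a$ with velocity $\theta$. Each of the others keeps one $I_a$ and its holomorphic two-form fixed, and moves the K\"ahler class with velocity $\xi_a$. In such a family the variation of the Ricci-flat form is closed, primitive and of type $(1,1)$, hence harmonic. Consequently the forms $\epsilon_a=\dot\omega_a-\chi_a$ are exact and solve the linearized hyperk\"ahler equations.

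Let $\dot I$ be the variation of $I$ corresponding to $(\epsilon_a)$. The form $\epsilon_2+i\epsilon_3$ is exact and has no $(0,2)$-part. Since $H^{0,1}=0$, its $(1,1)$-part is $\bar\partial$-exact. Up to a constant, this part is the contraction of $\dot I$ with $\omega_2+i\omega_3$. So the Kodaira--Spencer class vanishes, and after subtracting a Lie derivative we have $\dot I=0$.

Then $\epsilon_2+i\epsilon_3$ is an exact $(2,0)$-form, so it is zero. The form $\epsilon_1$ is exact and of type $(1,1)$. It is primitive because $\omega_1^{2n}=\omega_2^{2n}$, so it is zero as well.

Thus the original $\epsilon_a$ are the Lie derivatives of the $\omega_a$ along one vector field, and this field corrects the horizontal lift. It is unique because $M$ has no Killing fields. It depends smoothly on parameters because the Killing operator is overdetermined elliptic.

\heading{Appendix B: The flux through a cusp}

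Here we prove (\ref{flux}). We use the SYZ theorem \cite{EM,OA}: {\it a non-trivial nef isotropic line bundle on a compact irreducible hyperk\"ahler manifold is semiample, and a power of it defines a Lagrangian fibration.} We also use Matsushita's theorem \cite{Mat}: {\it if a line bundle is pulled back from an ample bundle on the base of a Lagrangian fibration, then its sections extend to the nearby deformations on which its class stays of type $(1,1)$.}

Put $T=T_t$. Its universal cover has a complex coordinate $z$ in which $x_2+ix_3=\sigma_0+z\ell$ for a fixed class $\sigma_0$. So the manifolds $(M,I)$ form holomorphic families locally over $T$. These families are unique up to automorphisms acting trivially on $H^2$, and such automorphisms form a finite, locally constant group \cite{Hu1,HT}. The families therefore glue over $\C$. An extension of $\Z^2$ by a finite group splits over a sublattice. So, after replacing $T$ by a finite cover, we get a compact holomorphic family $\pi:\M\to T$, to which the forms $\tilde x$ descend equivariantly.

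Since $W$ is free, the classes $x_1\cosh s+\alpha\sinh s$ all lie in one chamber, which is the K\"ahler cone. Hence $\ell$ is nef on every fibre. As $H^2(T,{\cal O}^*)=0$, the class $\ell$ comes from a line bundle on $\M$. By the two theorems above and the compactness of $T$, a power of this bundle defines a holomorphic map $p$ from $\M$ to a projective bundle over $T$. The image of $p$ has dimension $n+1$, and its general fibres are Lagrangian in the fibres of $\pi$.

On the dense open set where $p$ is a submersion onto the smooth part of its image, let ${\cal J}$ be the ideal of forms generated by the pull-backs of $(1,0)$-forms from the image. It contains $dz$, and
\begin{equation}\label{ideal}
{\cal J}^{\,n+2}=0 .
\end{equation}
We shall replace the forms $\tilde x$ by others adapted to ${\cal J}$.

Let $\hat\ell$ be the pull-back under $p$ of a curvature form of ${\cal O}(1)$, scaled to represent $\ell$ on the fibres. It is closed and lies in ${\cal J}$.

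Let $\hat\sigma$ be a $(2,0)$-form on $\M$ restricting to $\omega_2+i\omega_3$ on the fibres. It lies in ${\cal J}$ because the fibres of $p$ are Lagrangian. The relative form $\omega_2+i\omega_3$ is holomorphic and closed, so $d\hat\sigma=dz\wedge\mu$. On each fibre $\mu$ is closed and represents $\partial_z(\sigma_0+z\ell)=\ell$. By adding to $\hat\sigma$ a form $dz\wedge\beta$ we arrange that
\[
d\hat\sigma-dz\wedge\hat\ell=dz\wedge d\bar z\wedge\rho
\]
for a one-form $\rho$. This form $\rho$ is closed, hence exact, along the fibres. Adding a function times $dz\wedge d\bar z$ to $\hat\sigma$, we get $d\hat\sigma=dz\wedge\hat\ell$. Both corrections lie in ${\cal J}$.

The forms $\hat\ell$, $\hat\sigma-z\hat\ell$ and the conjugate of the latter give closed extensions $\hat x$ of all $x\in\ell^\perp\cap W$, equivariantly for the lattice of $T$. The forms $\tilde x$ are also closed, since $T$ is a surface. The difference $\hat x-\tilde x$ is exact on the fibres. Taking fibrewise primitives twice, as in Proposition \ref{lift}, we get
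\[
\hat x=\tilde x+d\gamma(x)+\pi^*\nu(x).
\]
Here $\gamma$ and $\nu$ are globally defined forms which depend linearly on $x$ in the flat bundle $\ell^\perp\cap W$ over $T$. Extend them linearly to the flat bundle $W$, and use the same formula to define $\hat x$ for all $x\in W$.

Replacing $\tilde x$ by $\hat x$ changes $\eta$ by an exact form and by a form with values in $q^nW^*$. So it does not change the integral in (\ref{flux}). That integral is therefore a constant multiple of
\[
\int_\M\hat\ell^{\,2j+1}\wedge\hat q^{\,n-j},\qquad
\hat q=2\,\hat\ell\wedge\hat\ell'+\hat\sigma\wedge\overline{\hat\sigma}.
\]
Here $\ell'\in W$ is the isotropic vector orthogonal to $x_2,x_3$ with $q(\ell,\ell')=1$, so that $\hat q$ is the image of the tensor $q^{-1}\in S^2W$. Both $\hat\ell$ and $\hat q$ lie in ${\cal J}$, so the integrand lies in ${\cal J}^{\,n+j+1}$. For $j\geq1$ it vanishes by (\ref{ideal}). This proves (\ref{flux}). $\blacksquare$

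\medskip
For the existence of MBM classes when $b_2\geq5$, the following argument can be used instead. Suppose that there are no MBM classes. Then $F$ is the connected manifold of all oriented orthonormal triples.

Let ${\cal U}\cong\R^{b_2-2}$ be the unipotent radical of the stabilizer of $\ell$ in $G$, with Lie algebra $\mathfrak u$. Put ${\cal P}=S^{2n+1}H^*/q^nH^*$. The restriction of $\eta$ to a ${\cal U}$-orbit in $F$ defines a class in
\[
H^2(\Gamma\cap{\cal U},{\cal P})=H^2(\mathfrak u,{\cal P}).
\]
This class does not depend on the orbit, because $F$ is connected. So it is invariant under the stabilizer of $\ell$ in $\Gamma$. By Borel's density theorem it is invariant under $\so(\ell^\perp/\ell)$, since $\ell^\perp/\ell$ is indefinite of rank at least three.

The module ${\cal P}$ is the sum of the spaces of harmonic polynomials of degrees $m=3,5,\dots,2n+1$. By Kostant's theorem \cite{Ko}, the $\so(\ell^\perp/\ell)$-modules in $H^2$ of the summand of degree $m$ have highest weights with first coordinate $m+1$. None of them is trivial, so the class is zero. Restricting it to the torus $T$ and to $W$ gives (\ref{flux}). Lemma \ref{rat}, applied to any rational $W$, now gives a contradiction without the SYZ theorem.

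\end{document}
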